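\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XI}{X_{\mathrm{I}}}
\newcommand{\XII}{X_{\mathrm{II}}}
\newcommand{\Cst}{C_{\mathrm{st}}}
\newcommand{\Dst}{D_{\mathrm{st}}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\id}{\mathrm{id}}
\newcommand{\PD}{\mathrm{PD}}

\begin{document}

\title{Homeomorphic Horikawa surfaces are diffeomorphic}
\author{Claude}
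\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the two deformation types of Horikawa surfaces with $K^2=16r$ are diffeomorphic for every $r\ge 1$, and that their canonical symplectic structures are symplectomorphic. It follows that both types contain a pair of smoothly embedded rational homology balls whose rational blow-up is an elliptic surface.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{Horikawa surface} is a minimal complex surface of general type with $K^2=2p_g-4$. Horikawa~\cite{Horikawa} proved that these surfaces are simply connected, and that those with a given $K^2$ form one deformation class unless $8$ divides $K^2$. For $K^2=8(m-1)$ with $m\ge2$ there are exactly two classes, represented by the following surfaces:
\begin{itemize}
\item $\XI(m)$ is a double cover of $\CP^1\times\CP^1$ branched along a smooth curve of bidegree $(6,4m)$.
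\item $\XII(m)$ is a double cover of the Hirzebruch surface $\FF_{2m}$ branched along the negative section $\Delta$ and a disjoint smooth curve in $|5\Delta+10mf|$, where $f$ is a fiber.
\end{itemize}
For even $m$, only the second is spin. For odd $m$, both are homeomorphic to $(8m-3)\CP^2\,\sharp\,(32m-3)\overline{\CP}{}^2$, and their Seiberg--Witten invariants agree. The \emph{Horikawa problem}, which goes back to \cite{Horikawa}, asks whether they are diffeomorphic. Its symplectic version, studied by Auroux~\cite{Auroux-2006}, asks whether they are symplectomorphic when each carries a K\"ahler form in its canonical class. By Moser's theorem, this \emph{canonical symplectic structure} is independent of the form and of the branch curve.

The problem is closely tied to embeddings of the rational homology balls $B_{p,q}$. Fintushel--Stern~\cite{FS} obtained Horikawa surfaces by rationally blowing down elliptic surfaces, and Lee--Park~\cite{Lee-Park} realized this surgery by a $\mathbb{Q}$-Gorenstein smoothing. H.~Park--J.~Park--Shin~\cite{PPS} located embedded balls, and identified their rational blow-ups, by comparing two degenerations with the same general fiber; see \cite{Lisca-Parma,Golla-Owens} for later embeddings. For the Horikawa problem one would like to compare two smoothings of the same central fiber. The normal candidates were classified by Monreal--Negrete--Urz\'ua~\cite{MNU} and Akaike--Enokizono--Hattori--Koto~\cite{AEHK}, and Rana--Rollenske~\cite{RR} described non-normal surfaces which are limits of both types. A common non-normal limit, however, does not by itself give a diffeomorphism.

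In this paper we answer both versions of the problem.

\begin{maintheorem}[Theorems~\ref{theorem:diffeo} and~\ref{theorem:symplecto}]
For every odd $m\ge3$, the surfaces $\XI(m)$ and $\XII(m)$ are diffeomorphic. Moreover, their canonical symplectic structures are symplectomorphic.
\end{maintheorem}

Thus two Horikawa surfaces are diffeomorphic if and only if they are homeomorphic (Corollary~\ref{corollary:classification}). Also, $\XII(m)$ contains two disjoint copies of $B_{4m-3,1}$ whose rational blow-up is a minimal elliptic surface (Corollary~\ref{corollary:balls}).

We are not aware of an earlier solution for any odd $m\ge3$. The closest result we know is that of Auroux~\cite{Auroux-2006}, who showed that $\XI(3)$ and $\XII(3)$ differ by a Luttinger surgery. Diffeomorphic surfaces of general type which are not deformation equivalent were first found by Manetti~\cite{Manetti}, and simply connected ones by Catanese--Wajnryb~\cite{CW}. Catanese~\cite{Catanese} proved that Manetti's examples, which are not simply connected, are canonically symplectomorphic.

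The proof starts from a non-normal limit of $\XII(m)$. Its normalization is an elliptic surface $Y$, and the preimage of its double curve is a hyperelliptic curve $C\subset Y$. Both Horikawa surfaces are obtained from $Y-C$ by attaching the same piece, and the two gluings differ by an odd rotation of the normal bundle of $C$. We show that this rotation extends to a diffeomorphism of $Y$. The key is a vanishing disk for $C$ whose boundary is not symmetric under the hyperelliptic involution. Together with the algebraic monodromy, it produces the whole mapping class group of $C$.

Several ingredients come from earlier work. We change the branch curve by the braiding construction of Auroux--Donaldson--Katzarkov~\cite{ADK}, as in \cite{Auroux-2006}, and recognize the result by the isotopy theorem of Siebert--Tian~\cite{ST}. Extending a Dehn twist of a surface to an ambient $4$-manifold is a known device (cf.~Hirose--Yasuhara~\cite{HY}), related to the fishtail twist used by Gompf~\cite{Gompf}. The idea of undoing a twisted gluing by a large group of mapping classes also appears in \cite{CW}.

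Section~\ref{section:elliptic} introduces the pair $(Y,C)$. Section~\ref{section:disks} contains the main technical result, Proposition~\ref{proposition:odd}. We construct the diffeomorphism in Section~\ref{section:diffeo} and improve it to a symplectomorphism in Section~\ref{section:symplectic}. Section~\ref{section:blowup} gives the application to rational blow-ups.

\section{Horikawa surfaces and elliptic surfaces}
\label{section:elliptic}

We first fix a degeneration of $\XII(m)$. From now on $m\ge3$ is odd, $d=2m$, and $W=\FF_d$. We drop $m$ from the notation.

\subsection{A non-normal degeneration}

Let $x$ be an affine coordinate on the base of $W$ and let $f$ be the fiber over $\infty$. Let $w\in\CC\cup\{\infty\}$ be a fiber coordinate on $W-f$ with $\Delta=\{w=0\}$. The sections of the very ample bundle $\OO(4\Delta+5df)$ are the polynomials
\[
Q=a_0(x)+a_1(x)w+\dots+a_4(x)w^4,\qquad \deg a_j\le (j+1)d .
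\]
Let $\mathcal{U}$ be the Zariski open set of those $Q$ for which $R=\{Q=0\}$ is smooth and $R+\Delta+f$ has normal crossings. For $Q\in\mathcal{U}$, the curve $R$ is connected and $a_0$ has $d$ distinct roots.

Let $\pi\colon Y\to W$ be the double cover $y^2=Q$, and put $C=\pi^{-1}(\Delta)$ and $F=\pi^{-1}(f)$. Then $C$ is the hyperelliptic curve $y^2=a_0(x)$, of genus $m-1\ge2$. It meets $F$ transversally in two points. The double cover formulas give
\begin{equation}\label{equation:canonical}
K_Y=(3m-2)F,\qquad C^2=-4m,\qquad K_Y+C=\pi^*H,
\end{equation}
where $H=\Delta+(3m-2)f$. The class $H$ is ample because $H\cdot\Delta=m-2>0$. Since $2\Delta+5mf$ is ample, Kodaira vanishing gives $b_1(Y)=0$.

Let $p\colon L\to W$ be the total space of $\OO(3\Delta+5mf)$, with fiber coordinate $z$. We regard $\Delta$ as a curve in the zero section. For $\epsilon\ge0$ put
\[
b_\epsilon=w(\epsilon+wQ),\qquad X_\epsilon=\{z^2=b_\epsilon\}\subset L .
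\]
For small $\epsilon>0$, the curve $R_\epsilon=\{\epsilon+wQ=0\}$ is disjoint from $\Delta$, and it is obtained from $\Delta\cup R$ by smoothing all $d$ nodes. Hence $X_\epsilon$ is a surface $\XII$, with canonical class $p^*H$. The normalization of $X_0$ is
\[
\nu\colon Y\to X_0,\qquad \nu(x,w,y)=(x,w,wy).
\]
It identifies $Y-C$ with $X_0-\Delta$. It is an immersion except at the $d$ points $w=y=0$, which we call the \emph{pinch points}.

\subsection{Monodromy}\label{subsection:monodromy}

On $W-f$ we also use the fiber coordinate $u=1/(x-w)$, in which $\Delta=\{xu=1\}$. The zero set of the section $Q_0=(x-w)^4-1$ in $W-f$ is $\{u^4=1\}$. We fix $Q\in\mathcal{U}$ so close to $Q_0$ that
\begin{equation}\label{equation:bidisk}
R\cap\{|x|\le3,\ |u|\le 2/3\}=\varnothing
\end{equation}
and $a_0$ has exactly four roots in $\{|x|\le2\}$, all in the interior.

Call these roots $x_1,\dots,x_4$ and the remaining ones $x_5,\dots,x_d$. Join $x_1,\dots,x_d$ in this order by an embedded arc in $\CC$ which crosses $\{|x|=2\}$ once. For $1\le j\le d-1$, let $c_j\subset C-F$ be the circle lying over the subarc from $x_j$ to $x_{j+1}$.

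\begin{lemma}\label{lemma:monodromy}
For $1\le j\le d-1$, there is a loop in $\mathcal{U}$ whose monodromy is a diffeomorphism $\varphi_j$ of $(Y,C,F)$ that restricts on $C-F$, up to isotopy, to the Dehn twist along $c_j$.
\end{lemma}

\begin{proof}
The triples $(Y,C,F)$ form a differentiably locally trivial family over $\mathcal{U}$. Let $\mathcal{V}$ be the space of polynomials of degree $d$ with distinct roots. The set $\mathcal{U}$ is the complement of a proper subvariety in the product of $\mathcal{V}$ and a vector space. So $Q\mapsto a_0$ induces a surjection $\pi_1(\mathcal{U})\to\pi_1(\mathcal{V})$. Consider the loop in $\mathcal{V}$ which fixes the leading coefficient and exchanges $x_j$ and $x_{j+1}$ by a half twist along the subarc. Its monodromy on the affine curve $y^2=a_0(x)$ is the Dehn twist along $c_j$. Any lift of its class to $\pi_1(\mathcal{U})$ has the required property.
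\end{proof}

\begin{example}\label{example:m=3}
For $m=3$, the Horikawa surfaces have $K^2=16$ and $p_g=10$. The surface $Y$ has $K_Y=7F$, and $C$ is a bisection of genus $2$ with $C^2=-12$. The circles $c_1,\dots,c_5$ form the usual chain on $C$.
\end{example}

\section{Vanishing disks and twists}
\label{section:disks}

We now construct diffeomorphisms of $Y$ which fix $C$ pointwise and rotate its normal bundle. In this section, an isotopy of diffeomorphisms of the pair $(Y,C)$ preserves $C$ at all times.

Let $\Phi$ be an orientation-preserving diffeomorphism of $Y$ with $\Phi|_C=\id$. Its action on the normal bundle of $C$ is homotopic to multiplication by a function $C\to S^1$. We denote the class of this function by $n(\Phi)\in H^1(C;\ZZ)$.

\subsection{Twists along vanishing disks}

In $\CC^2$ put
\[
\Cst=\{z_1z_2=1\},\qquad \Dst=\{z_2=\bar z_1,\ |z_1|\le1\}.
\]

\begin{definition}
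An embedded disk $D\subset Y$ is a \emph{vanishing disk} if the triple $(Y,C,D)$ is diffeomorphic near $D$ to $(\CC^2,\Cst,\Dst)$ near $\Dst$.
\end{definition}

\begin{lemma}\label{lemma:twist}
Every neighborhood of $\Dst$ contains the support of a compactly supported isotopy $h_t$ of $\CC^2$, with $h_0=\id$, such that:
\begin{enumerate}
\item $h_1$ preserves the function $z_1z_2$ near $\Cst$, and restricts on $\Cst$ to a Dehn twist along $\partial\Dst$;
\item each $h_t(\Cst)$ is symplectic for the standard form of $\CC^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The quotient map of the circle action $(e^{i\theta}z_1,e^{-i\theta}z_2)$ is the proper map
\[
(\zeta,r)=(z_1z_2,\ |z_1|^2-|z_2|^2)\colon\CC^2\to\CC\times\RR .
\]
Away from the origin it is a principal circle bundle, with Euler number $\pm1$ on a sphere around the origin. The curve $\Cst$ is the preimage of the line $\Lambda=\{\zeta=1\}$, and $\Dst$ is the preimage of the segment $[0,1]\times\{0\}$.

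Let $\gamma(t)$, $0\le t\le1$, be a loop based at $1$ which bounds a thin convex region around $[0,1)$. Let $\rho(r)$ be a bump function with small support, with values in $[0,1]$ and $\rho(0)=1$. Put $\gamma_r=1+\rho(r)(\gamma-1)$. The curves
\[
\Lambda_t=\{(\gamma_r(t),r):r\in\RR\}
\]
miss the origin, and $\Lambda_0=\Lambda_1=\Lambda$. Their moving parts sweep out a sphere, close to the segment, which has degree $\pm1$ around the origin.

Cut off the vector field $(\partial_t\gamma_r(t),0)$ outside a thin tube around $\Lambda_t$. Its flow translates a neighborhood of $\Lambda$ within each plane $r=\text{const}$. So the time-one map is the identity near $\Lambda$. Let $h_t$ be the horizontal lift of this flow for some connection.

Near $\Cst$, the map $h_1$ preserves $\zeta$ and $r$. It rotates the circle over $(1,r)$ by the holonomy along $\gamma_r$. This holonomy is trivial for large $|r|$, and its degree as a function of $r$ is the Euler number $\pm1$ of the bundle over the swept sphere. This proves (1).

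The surface $h_t(\Cst)$ is the preimage of $\Lambda_t$. It is invariant under the circle action, and $r$ has no critical point on it. Since $r$ is a multiple of the moment map, (2) follows.
\end{proof}

For a vanishing disk $D$, we transplant $h_1$ to $Y$ and extend it by the identity. We call the resulting diffeomorphism of $(Y,C)$, or its inverse, a \emph{twist along $D$}.

\begin{proposition}\label{proposition:two-disks}
Let $D$ and $D'$ be vanishing disks with the same boundary $\ell$; their interiors may intersect. Let $h_D$ and $h_{D'}$ be twists along them, both right-handed on $C$. Then $h_D^{-1}h_{D'}$ is isotopic to a diffeomorphism $\Phi$ of $(Y,C)$ such that
\[
\Phi|_C=\id,\qquad n(\Phi)=k\,\PD[\ell],\qquad k\equiv\langle w_2(Y),[D\cup D']\rangle \pmod 2 .
\]
\end{proposition}

\begin{proof}
Take an annulus in $C$ around $\ell$, with coordinates $(\theta,s)$. Write the Dehn twist as $\tau(\theta,s)=(\theta+2\pi\beta(s),s)$, where $\beta$ goes from $0$ to $1$. The inward normals of $D$ and $D'$ along $\ell$ determine two trivializations of the normal bundle of $C$ over the annulus. Up to homotopy they differ by $e^{ik\theta}$ for some integer $k$.

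In the model, the trivialization determined by $\Dst$ is $d(z_1z_2)$. By Lemma~\ref{lemma:twist}(1), up to isotopy of bundle maps, each twist acts on the normal bundle as $\tau\times\id$ in its own trivialization, and as the identity outside the annulus. Therefore $h_D^{-1}h_{D'}$ acts, up to isotopy, as the bundle map over $\id_C$ given by multiplication by
\[
e^{ik(\theta+2\pi\beta(s))}\,e^{-ik\theta}=e^{2\pi ik\beta(s)} .
\]
An isotopy of bundle maps is induced by an ambient isotopy of the pair. This gives $\Phi$ with $n(\Phi)=k\,\PD[\ell]$, for a suitable orientation of $\ell$.

It remains to compute the parity of $k$. Frame $TY|_\ell$ by $\partial_\theta$, $\partial_s$ and one of the two trivializations. The obstruction in $\pi_1(SO(4))=\ZZ/2$ to extending the first frame over $D$ equals the obstruction to extending the second over $D'$, since both are computed in the same model. The two frames differ by $k$ full rotations in a plane. Hence the clutching class of $TY$ over the sphere $D\cup D'$ is $k$ modulo $2$.
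\end{proof}

\subsection{An odd rotation of the normal bundle}

By \eqref{equation:bidisk}, the cover $\pi$ is trivial over the bidisk $\{|x|<5/2,\ |u|<2/3\}$. Let $U\subset Y-F$ be one of its two sheets. In the coordinates
\begin{equation}\label{equation:chart}
z_1=x/2,\qquad z_2=2u
\end{equation}
on $U$, the curve $C$ is $\{z_1z_2=1\}$. Hence
\[
D_0=\{z_2=\bar z_1,\ |z_1|\le1\}\subset U
\]
is a vanishing disk. Its boundary $c_0$ is one of the two lifts of the circle $\{|x|=2\}$. Thus $c_0$ is a boundary component of a regular neighborhood of $c_1\cup c_2\cup c_3$; it meets $c_4$ once and misses the other $c_j$.

Fix an isotopy $h_t$ as in Lemma~\ref{lemma:twist} with support in $U$, and put $h=h_1$. Let $\Gamma$ be the group of diffeomorphisms of $(Y,C)$ generated by $h$, by $\varphi_1,\dots,\varphi_{d-1}$, and by those isotopic to the identity.

\begin{proposition}\label{proposition:odd}
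There are an odd integer $k$ and an element $\Phi\in\Gamma$ such that $\Phi|_C=\id$ and $n(\Phi)=k\,\PD[c_{d-1}]$.
\end{proposition}

\begin{proof}
Let $\Gamma_F\subset\Gamma$ be the subgroup preserving $F$. It contains $h$ and all $\varphi_j$. Let $\mathcal{S}$ be the orbit of $c_0$ under $\Gamma_F$. Every curve in $\mathcal{S}$ bounds a vanishing disk $\varphi(D_0)$, with $\varphi\in\Gamma_F$, which is disjoint from $F$. The twist $\varphi h\varphi^{-1}$ along this disk lies in $\Gamma$.

An isotopy of a curve in $C-F$ extends to an isotopy of $(Y,C)$ supported away from $F$. So $\mathcal{S}$ is closed under isotopy in $C-F$. By Lemmas~\ref{lemma:monodromy} and~\ref{lemma:twist}, it is invariant under the group generated by the Dehn twists along $c_0,c_1,\dots,c_{d-1}$.

Let $\Sigma\subset C-F$ be the preimage of a disk which contains $\{|x|\le2\}$ and the arc from $x_1$ to $x_{d-1}$, but not $x_d$. It has genus $m-1$ and one boundary component. The twists along $c_0,c_1,\dots,c_{d-2}$ are the Humphries generators of its mapping class group \cite{Humphries}, \cite[\S4.4]{FM}. Hence $\mathcal{S}$ contains every nonseparating simple closed curve in $\Sigma$.

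In particular $c_{d-2}\in\mathcal{S}$. The curves $c_{d-2}$ and $c_{d-1}$ meet once, so a product of their twists takes the first to the second. Thus $c_{d-1}\in\mathcal{S}$. Next, let $P$ be a thin disk around the arc from $x_1$ to $x_{d-2}$, and let $\ell'\subset\Sigma$ be one of the two lifts of $\partial P$. It meets $c_{d-2}$ once, so it is nonseparating, and $\ell'\in\mathcal{S}$. Let $D$ and $D''$ be the resulting vanishing disks, disjoint from $F$, with boundaries $c_{d-1}$ and $\ell'$.

The disk complementary to $P$ in $\CP^1$ contains $\infty$ and exactly two branch points, $x_{d-1}$ and $x_d$. Its preimage in $C$ is an annulus with core $c_{d-1}$, and the hyperelliptic involution exchanges the two halves of this annulus. So the half $Z$ bounded by $c_{d-1}$ and $\ell'$ contains exactly one point of $C\cap F$. Consequently
\[
[D\cup Z\cup D'']\cdot F\equiv1\pmod 2 .
\]
Slide $\ell'$ across $Z$ onto $c_{d-1}$ by an isotopy of $(Y,C)$. This carries $D''$ to a vanishing disk $D'$ with boundary $c_{d-1}$, which again has a twist in $\Gamma$. The sphere $D\cup D'$ is homotopic to $D\cup Z\cup D''$. Since $m$ is odd, \eqref{equation:canonical} shows that $w_2(Y)$ is dual to $F$. Therefore $\langle w_2(Y),[D\cup D']\rangle=1$, and Proposition~\ref{proposition:two-disks} completes the proof.
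\end{proof}

\begin{example}[Continued from Example~\ref{example:m=3}]
For $m=3$ one may take $\ell'=c_0$ and $D''=D_0$. The curves $c_0$ and $c_5$ are isotopic in $C$, and the annulus between them meets $F$ once.
\end{example}

\section{Diffeomorphisms of Horikawa surfaces}
\label{section:diffeo}

We now show that the rotation in Proposition~\ref{proposition:odd} accounts for the difference between $\XI$ and $\XII$. Fix $k$ as in that proposition. Fix also a K\"ahler form $\omega_W$ on $W$ in the class $H$ which is invariant under the rotations $w\mapsto e^{i\theta}w$.

\subsection{Braiding the branch curve}

Take a thin disk around the arc from $x_{d-1}$ to $x_d$, and let $A\subset\CC$ be a narrow closed annulus around its boundary. Then $a_0$ does not vanish on $A$ and has a square root there.

For $x\in A$ and small $\epsilon$, the function $w\mapsto b_\epsilon=\epsilon w+a_0w^2+\cdots$ has a unique critical point near $0$, and it is nondegenerate. Completing the square gives a fiber coordinate $v=v(x,w,\epsilon)$ near $\Delta$, holomorphic in all variables, such that
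\[
b_\epsilon=v^2-\delta,\qquad \delta=\delta(x,\epsilon)=\frac{\epsilon^2}{4a_0(x)}\bigl(1+O(\epsilon)\bigr),\qquad v(x,w,0)=w\sqrt{Q}.
\]
Put $\xi=v+z$ and $\xi'=v-z$. Then $(x,\xi,\xi')$ are coordinates on $L$ near the part of $\Delta$ over $A$, and $X_\epsilon=\{\xi\xi'=\delta\}$ there.

Let $\beta\colon A\to[0,1]$ be a smooth function equal to $0$ near one boundary circle and to $1$ near the other. Put $g=e^{2\pi ik\beta}$. Fix a small $\eta>0$ and a cutoff function $\chi(|v|)$ equal to $1$ for $|v|\le\eta$ and to $0$ for $|v|\ge2\eta$. Define a smooth section $b'_\epsilon$ by
\begin{equation}\label{equation:braided}
b'_\epsilon=v^2-\delta\cdot\bigl(1+\chi\cdot(g-1)\bigr)\quad\text{on }\{x\in A,\ |v|\le2\eta\},
\end{equation}
and by $b'_\epsilon=b_\epsilon$ elsewhere. Put
\[
B'_\epsilon=\{b'_\epsilon=0\}\subset W,\qquad X'_\epsilon=\{z^2=b'_\epsilon\}\subset L .
\]
Note that $X'_0=X_0$. We identify $X'_\epsilon$ by the following result.

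\begin{theorem}[Siebert--Tian~{\cite[Theorem~B and its proof]{ST}}]\label{theorem:ST}
Let $\omega$ be a K\"ahler form on a Hirzebruch surface with fiber class $f$. Let $B$ be a connected embedded $\omega$-symplectic surface with $B\cdot f\le7$. Then $B$ is isotopic, through $\omega$-symplectic surfaces, to a curve which is holomorphic for some $\omega$-tame Hirzebruch complex structure with fiber class $f$.
\end{theorem}

\begin{proposition}\label{proposition:type-I}
For small $\epsilon>0$, the surface $B'_\epsilon$ is $\omega_W$-symplectic. It is symplectically isotopic to a smooth curve of bidegree $(6,4m)$ for an $\omega_W$-tame complex structure isomorphic to $\CP^1\times\CP^1$. In particular, $X'_\epsilon$ is diffeomorphic to $\XI$.
\end{proposition}

\begin{proof}
The surface $B'_\epsilon$ is obtained from $\Delta\sqcup R_\epsilon$ by replacing the two annuli $v=\pm\sqrt\delta$ over $A$ with the annuli $v=\pm e^{\pi ik\beta}\sqrt\delta$. The new annuli are cut out transversally, and they converge to $\Delta$ in $C^1$ as $\epsilon\to0$. So $B'_\epsilon$ is symplectic, in the class $6\Delta+10mf$.

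One of the old annuli lies in $\Delta$, and its complement there consists of two disks. The other lies in $R_\epsilon$. Its complement in $R_\epsilon$ is connected, because $R$ is connected and $\Delta\cup R$ has nodes on both sides of $A$. Since $k$ is odd, the new annuli join each of the two disks to this connected complement. Hence $B'_\epsilon$ is connected.

By Theorem~\ref{theorem:ST}, it is symplectically isotopic to a smooth irreducible curve $B$ in some $\FF_e$, where $e$ is necessarily even. As $B$ is not the negative section, it is nef, so $H^1(\OO(B))=0$. Thus $B$ persists under a small deformation of $\FF_e$ to $\FF_0$, and we may assume $e=0$. The second ruling then has class $\sigma=\Delta+mf$, and $[B]=6\sigma+4mf$.
\end{proof}

\subsection{Gluing}

On a small neighborhood of $\Delta$ in $L$, define an embedding $G_\epsilon$ into $L$ by
\[
G_\epsilon(x,\xi,\xi')=(x,\ g(x)\xi,\ \xi')\quad\text{for }x\in A,
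\]
and by the identity elsewhere. It depends smoothly on $\epsilon\ge0$. It maps $X_\epsilon$ into $X'_\epsilon$, since the latter is $\{\xi\xi'=g\delta\}$ near $\Delta$ over $A$.

The map $G_0$ lifts through $\nu$ to a neighborhood of $C$ in $Y$. Call this lift $G$. The preimage of $A$ in $C$ consists of two annuli, whose cores are isotopic to $c_{d-1}$. Near the annulus $y=\sqrt{a_0}$ we have $G(x,v)=(x,g(x)v)$, and near the rest of $C$ the map $G$ is the identity. After replacing $\beta$ by $1-\beta$ if necessary, we have
\begin{equation}\label{equation:nG}
G|_C=\id,\qquad n(G)=k\,\PD[c_{d-1}] .
\end{equation}

\begin{lemma}\label{lemma:gluing}
Let $\Phi$ be a diffeomorphism of $Y$ which equals $G$ near $C$. Let $N$ be a sufficiently small open neighborhood of $\Delta$ in $L$. Then there is a compact domain $Y_1\subset Y-C$ and, for small $\epsilon>0$, there are embeddings $j_\epsilon\colon Y_1\to X_\epsilon$ and diffeomorphisms $\Psi_\epsilon\colon X_\epsilon\to X'_\epsilon$ such that:
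\begin{enumerate}
\item $X_\epsilon-j_\epsilon(Y_1)$ lies in $N$, and $\Psi_\epsilon=G_\epsilon$ on it;
\item $j_\epsilon\to\nu$ and $\Psi_\epsilon j_\epsilon\to\nu\Phi$ in $C^\infty(Y_1,L)$ as $\epsilon\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_1$ be the complement of an open tube around $C$. Take the tube so thin that $\nu$ maps its closure into $N$ and $\Phi=G$ near its closure. The families $\{X_\epsilon\}$ and $\{X'_\epsilon\}$ are smooth over the $\epsilon$-line near $\nu(Y_1)$ and $\nu\Phi(Y_1)$, respectively. Near the boundaries of these domains, the maps $G_\epsilon$ identify the two families.

Choose lifts of $\partial/\partial\epsilon$ to the two families which correspond under this identification. Their flows deform $\nu|_{Y_1}$ and $\nu\Phi|_{Y_1}$ to embeddings $j_\epsilon\colon Y_1\to X_\epsilon$ and $j'_\epsilon\colon Y_1\to X'_\epsilon$, with $j'_\epsilon=G_\epsilon j_\epsilon$ near $\partial Y_1$. By properness, the rest of $X_\epsilon$ lies in $N$ for small $\epsilon$.

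Define $\Psi_\epsilon$ to be $j'_\epsilon j_\epsilon^{-1}$ on $j_\epsilon(Y_1)$ and $G_\epsilon$ on the rest. It is a local diffeomorphism between closed connected manifolds, hence a covering. Its target is simply connected by Proposition~\ref{proposition:type-I}, so it is a diffeomorphism.
\end{proof}

\begin{theorem}\label{theorem:diffeo}
For every odd $m\ge3$, the surfaces $\XI(m)$ and $\XII(m)$ are diffeomorphic.
\end{theorem}

\begin{proof}
Let $\Phi$ be as in Proposition~\ref{proposition:odd}. By \eqref{equation:nG}, both $\Phi$ and $G$ fix $C$ pointwise, and their actions on its normal bundle are homotopic. By the uniqueness of tubular neighborhoods, we may isotope $\Phi$ so that it equals $G$ near $C$. Lemma~\ref{lemma:gluing} and Proposition~\ref{proposition:type-I} now give $\XII\cong X_\epsilon\cong X'_\epsilon\cong\XI$.
\end{proof}

\begin{corollary}\label{corollary:classification}
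Two Horikawa surfaces are diffeomorphic if and only if they are homeomorphic.
\end{corollary}

\begin{proof}
Homeomorphic Horikawa surfaces have the same Euler number $5K^2+36$, hence the same $K^2$. By \cite{Horikawa}, either they are deformation equivalent, or they are deformations of $\XI(m)$ and $\XII(m)$ for some odd $m\ge3$.
\end{proof}

\section{Canonical symplectic structures}
\label{section:symplectic}

We repeat the construction while keeping track of symplectic forms. Put
\[
\Omega=p^*\omega_W+\ddb\|z\|^2,
\]
where the Hermitian metric on $L$ is scaled down so that $\Omega$ is K\"ahler on a neighborhood of $X_0$. For small $\epsilon>0$, the restriction of $\Omega$ to $X_\epsilon$ is the canonical symplectic structure of $\XII$.

\subsection{The form on the braided surface}

Let $X\to W$ be a double cover branched along an $\omega_W$-symplectic surface. Let $\alpha$ be an exact $2$-form on $X$ which is positive on the kernel of the differential along the ramification surface. Then the pullback of $\omega_W$ plus $\lambda\alpha$ is symplectic for small $\lambda>0$. Up to symplectomorphism, this form does not depend on $\alpha$ or $\lambda$, and it is unchanged by symplectic isotopies of the branch surface; see \cite[Proposition~10]{Auroux-2000} and \cite[\S3]{ADK}.

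If the branch surface is holomorphic for an $\omega_W$-tame complex structure, then this form tames the complex structure of $X$. It is therefore isotopic to any K\"ahler form in its class.

\begin{lemma}\label{lemma:form-on-X'}
For small $\epsilon>0$, the restriction of $\Omega$ to $X'_\epsilon$ is symplectic, and it is isomorphic to the canonical symplectic structure of $\XI$.
\end{lemma}

\begin{proof}
We claim that $\Omega+s\,p^*\omega_W$ is nondegenerate on $X'_\epsilon$ for all $s\ge0$. This is clear where $X'_\epsilon$ coincides with the complex surface $X_\epsilon$.

In the region of \eqref{equation:braided}, the equation of $X'_\epsilon$ is $\xi\xi'=\delta_1$, where $d\delta_1=O(\epsilon^2)$. At each of its points either $|\delta_1|=|\delta|$ or $|v|\ge\eta$. Hence $\max(|\xi|,|\xi'|)\ge c\epsilon$ for a constant $c>0$. So the tangent spaces of $X'_\epsilon$ are $O(\epsilon)$-close to complex planes of the form $\{a\,d\xi+a'\,d\xi'=0\}$.

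These planes form a compact family, and $dx\ne0$ on each of them. So $\Omega^2$ and $\Omega\wedge p^*\omega_W$ are positive on them, and hence on $X'_\epsilon$ for small $\epsilon$. Also $(p^*\omega_W)^2\ge0$ on $X'_\epsilon$, because $p$ restricts to an orientation-preserving branched cover. This proves the claim.

Dividing by $1+s$, we obtain a path of cohomologous symplectic forms from $\Omega$ to $p^*\omega_W+\lambda\,\ddb\|z\|^2$, with $\lambda>0$ arbitrarily small. The lemma follows from Moser's theorem, Proposition~\ref{proposition:type-I} and the facts recalled above.
\end{proof}

\subsection{Symplectic representatives of $\Gamma$}

The form $\omega_0=\nu^*\Omega$ represents $K_Y+C$, and it is K\"ahler away from the pinch points. Choose small disjoint coordinate balls centered at the pinch points, whose closures miss the part of $Y$ over $A$. Let $\psi$ be a function supported in these balls which is a positive multiple of the squared radius near each center. After scaling $\psi$ down, the form
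\[
\omega=\omega_0+\ddb\psi
\]
is K\"ahler on all of $Y$.

Call a symplectic form on $Y$ \emph{adapted} if it is positive on $C$. Moser's argument turns a path of cohomologous adapted forms into an isotopy of $(Y,C)$. Indeed, one adds to each primitive the differential of a function vanishing on $C$, chosen so that the sum vanishes on the symplectic normal bundle of $C$. The Moser vector field is then tangent to $C$. This correction can be supported arbitrarily close to the support of the primitive.

The next lemma is a one-parameter version of inflation along a negative surface; cf.~Li--Usher~\cite{LU}.

\begin{lemma}\label{lemma:inflation}
Let $\kappa_t$, $0\le t\le1$, be a path of adapted forms in the classes $K_Y+C+r_tF$, where $r_t\ge0$ and $r_0=r_1=0$. Then $\kappa_0$ and $\kappa_1$ are joined by a path of adapted forms in the class $K_Y+C$.
\end{lemma}

\begin{proof}
By \eqref{equation:canonical}, we may rescale so that $[\kappa_t]=K_Y+(1-s_t)C$, with $0\le s_t<1$ and $s_0=s_1=0$. Apply the symplectic neighborhood theorem with parameters. On a tube around $C$ it gives
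\[
\kappa_t=\sigma_t+d(\mu\alpha_t),\qquad d\alpha_t=e_t\sigma_t,\qquad e_t=-C^2/\kappa_t(C)>0 .
\]
Here $\sigma_t$ is the pullback of $\kappa_t|_C$, the connection form $\alpha_t$ has fiber integral $1$, and $\mu\ge0$ is the moment map of the fiber rotation.

Let $\rho(\mu)$ be a nonincreasing cutoff function, equal to $1$ near $0$ and supported in the tubes. Then $-d(\rho\alpha_t)$ extends smoothly over $C$ and represents $\PD[C]$. With $\phi=\mu-s_t\rho$, we have
\[
\kappa_t-s_t\,d(\rho\alpha_t)=(1+e_t\phi)\,\sigma_t+\phi'\,d\mu\wedge\alpha_t .
\]
Now $\phi'\ge1$, and $1+e_t\phi\ge1-e_ts_t=(K_Y+C)\cdot C/\kappa_t(C)>0$. So these forms give the required path.
\end{proof}

\begin{proposition}\label{proposition:symplectic-Gamma}
Every element of $\Gamma$ is isotopic, through diffeomorphisms of $(Y,C)$, to a symplectomorphism of $\omega$.
\end{proposition}

\begin{proof}
It suffices to treat the generators $\varphi_j$ and $h$. For each of them it suffices to join $\omega$ to its pullback by a path of cohomologous adapted forms.

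The class $K_Y+C=\pi^*H$ is ample for every member of $\mathcal{U}$. Along the loop defining $\varphi_j$, choose K\"ahler forms in this class, beginning and ending with $\omega$. Trivializing the family along the loop gives a path from $\omega$ to $\varphi_j^*\omega$.

For $h$, we construct a symplectic form $\kappa$ on $Y$ with three properties: it tames the complex structure; its class is $K_Y+C+rF$ with $r\ge0$; and on $U$ it is a multiple of the standard form in the coordinates \eqref{equation:chart}.

Let $\sigma_u$ be an area form of total area $1$ on the $u$-sphere, which is a constant multiple of $i\,du\wedge d\bar u$ on $\{|u|\le2/3\}$. On $W-f$ we may write $\sigma_u-\omega_W=d\alpha$. Let $\rho(x)$ be a cutoff function equal to $1$ on $\{|x|\le3\}$. The closed form $\omega_W+d(\rho\alpha)$ is positive on every fiber, and it equals $\sigma_u$ over $\{|x|\le3\}$.

Add to it the pullback of an area form on the base. We take this area form to be very large on $\{|x|\ge3\}$. On $\{|x|\le5/2\}$ we take it to be the constant multiple of $i\,dx\wedge d\bar x$ for which the sum is proportional to $i(dz_1\wedge d\bar z_1+dz_2\wedge d\bar z_2)$ on the bidisk. The sum tames the complex structure of $W$, and its class is $H+rf$ with $r>0$. Pull it back to $Y$ and add a small exact form, supported near the ramification curve and positive on $\ker d\pi$. This gives $\kappa$.

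Now follow the segment from $\omega$ to $\kappa$, then the path $h_t^*\kappa$, and then the segment from $h^*\kappa$ to $h^*\omega$. The two segments consist of adapted forms, because taming forms make up a convex set. The middle path does too, by Lemma~\ref{lemma:twist}(2). Since $h$ acts trivially on $H^2(Y)$, Lemma~\ref{lemma:inflation} applies.
\end{proof}

\begin{proposition}\label{proposition:good-Phi}
There is a diffeomorphism $\Phi$ of $Y$, equal to $G$ near $C$, such that $(1-t)\omega_0+t\,\Phi^*\omega_0$ is nondegenerate on $Y-C$ for all $t\in[0,1]$.
\end{proposition}

\begin{proof}
\emph{Step 1.} By Proposition~\ref{proposition:symplectic-Gamma}, the map in Proposition~\ref{proposition:odd} is isotopic to a symplectomorphism $\Phi_1$ of $(Y,\omega)$ preserving $C$. The restriction $\Phi_1|_C$ is smoothly isotopic to the identity, hence also symplectically isotopic to it. We show that it is Hamiltonian.

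Let $M_C\subset M_Y$ be the mapping tori of $\Phi_1$, and let $\tilde\omega$ be the closed form on $M_Y$ induced by $\omega$. Write $T^v$ for vertical tangent bundles. The classes $[\tilde\omega]$ and $-c_1(T^vM_Y)+\PD[M_C]$ both restrict to $K_Y+C$ on $Y$. Since $b_1(Y)=0$, they are equal by the Wang sequence. By adjunction,
\[
[\tilde\omega]|_{M_C}=-c_1(T^vM_C).
\]
The symplectic isotopy identifies $M_C$ with $C\times S^1$. For a loop $\gamma$ in $C$, the right side vanishes on the torus $\gamma\times S^1$, while the left side computes the flux through $\gamma$. So the flux is zero, and $\Phi_1|_C$ is Hamiltonian \cite[\S10.2]{MS}.

\emph{Step 2.} Hamiltonian isotopies of $C$ extend to Hamiltonian isotopies of $(Y,C)$. So we may assume $\Phi_1|_C=\id$. The identity component of $\mathrm{Diff}(C)$ is contractible \cite{EE}, so these isotopies have not changed the class $n$. Hence $n(\Phi_1)=n(G)$.

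Over $A$, the fibers of $Y\to\CP^1$ are $\omega$-orthogonal to $C$. This holds because $\omega_W$ is rotation invariant, while $\ddb\|z\|^2$ is a multiple of $dz\wedge d\bar z$ along $z=0$. Thus $dG$ is symplectic along $C$. Both $d\Phi_1$ and $dG$ are the identity on $TC$, and they are homotopic automorphisms of the symplectic normal bundle. Composing with the flow of a Hamiltonian which is quadratic in the normal directions, we arrange that $d\Phi_1=dG$ along $C$.

Interpolate between $G$ and $\Phi_1$ with a cutoff function in a thin tube around $C$. As the two maps agree to first order along $C$, the result $\Phi_2$ is arbitrarily $C^1$-close to $\Phi_1$. So $\Phi_2$ is a diffeomorphism, it equals $G$ near $C$, and the segment from $\omega$ to $\Phi_2^*\omega$ is nondegenerate.

\emph{Step 3.} It remains to replace $\omega$ by $\omega_0$. The map $\Phi_2$ is the identity on tiny balls around the pinch points. Inside these balls, replace $\psi$ by a regularized maximum of $\psi$ and a small positive constant. The new function $\psi_2$ is plurisubharmonic in the tiny balls, constant near their centers, and equal to $\psi$ outside them.

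The form $\omega_2=\omega_0+\ddb\psi_2$ is K\"ahler away from the pinch points, and it equals $\omega$ outside the tiny balls. Hence the segment from $\omega_2$ to $\Phi_2^*\omega_2$ is nondegenerate away from the pinch points.

The primitive $i\bar\partial\psi_2$ of $\omega_2-\omega_0$, and hence its real part, vanishes near the pinch points and near the part of $Y$ over $A$. Moser's argument along the segment from $\omega_0$ to $\omega_2$ therefore gives a diffeomorphism $\Theta$ of $(Y,C)$ with $\Theta^*\omega_2=\omega_0$, which is the identity near those sets. Then $\Phi=\Theta^{-1}\Phi_2\Theta$ has the required properties.
\end{proof}

\begin{theorem}\label{theorem:symplecto}
For every odd $m\ge3$, the canonical symplectic structures of $\XI(m)$ and $\XII(m)$ are symplectomorphic.
\end{theorem}

\begin{proof}
The differential of $G_0$ is complex linear along $\Delta$, because $\xi=0$ there. So there is a neighborhood $N$ of $\Delta$ on which $G_\epsilon^*\Omega$ tames the complex structure of $L$ for all small $\epsilon$. Apply Lemma~\ref{lemma:gluing} to this $N$ and to the map $\Phi$ of Proposition~\ref{proposition:good-Phi}. On $X_\epsilon$ consider the closed forms
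\[
\Omega_t=(1-t)\,\Omega+t\,\Psi_\epsilon^*\Omega,\qquad 0\le t\le1 .
\]
Outside $j_\epsilon(Y_1)$, they tame the complex structure of $X_\epsilon$. On the compact set $Y_1$, the forms $j_\epsilon^*\Omega_t$ converge uniformly to the nondegenerate forms $(1-t)\omega_0+t\,\Phi^*\omega_0$. Hence all $\Omega_t$ are symplectic for small $\epsilon>0$.

In particular, $\Omega_0$ and $\Omega_1$ have the same first Chern class. The form $\Omega_0$ is the canonical symplectic structure of $\XII$. By Lemma~\ref{lemma:form-on-X'}, $\Omega_1$ is isomorphic to that of $\XI$. So each represents the negative of its first Chern class, and $[\Omega_0]=[\Omega_1]$. The theorem follows from Moser's theorem.
\end{proof}

\section{Rational blow-ups of Horikawa surfaces}
\label{section:blowup}

We return to smoothly embedded rational homology balls. Let $C_{n,1}$ be the linear plumbing of $n-1$ spheres with self-intersections $-(n+2),-2,\dots,-2$. Its boundary $L(n^2,n-1)$ also bounds the rational homology ball $B_{n,1}$. A \emph{rational blow-down} replaces $C_{n,1}$ by $B_{n,1}$, and a \emph{rational blow-up} does the reverse.

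Let $E(n)$ be the simply connected minimal elliptic surface with $\chi(\OO)=n$ and no multiple fibers. For $n\ge4$, it contains two disjoint copies of $C_{n-2,1}$ whose rational blow-down is diffeomorphic to a Horikawa surface with $K^2=2n-6$; see \cite{FS,Lee-Park}. This construction gives one Horikawa surface for each $n$. Taking $n=4m-1$ and applying Theorem~\ref{theorem:diffeo}, we obtain the same conclusion for both deformation types.

\begin{corollary}\label{corollary:balls}
Let $m\ge3$ be odd. Every Horikawa surface with $K^2=8(m-1)$, in particular $\XII(m)$, contains two disjoint smoothly embedded copies of $B_{4m-3,1}$. The rational blow-up along them is diffeomorphic to $E(4m-1)$.
\end{corollary}

For the embeddings constructed in \cite{PPS}, the rational blow-up is an iterated ordinary blow-up \cite[\S5]{PPS}. Here it is not, since $E(4m-1)$ contains no smoothly embedded sphere of self-intersection $-1$.

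\begin{example}[Continued from Example~\ref{example:m=3}]
The double cover of $\FF_6$ branched along $\Delta$ and a disjoint smooth curve in $|5\Delta+30f|$ contains $B_{9,1}\sqcup B_{9,1}$. Its rational blow-up along these balls is $E(11)$.
\end{example}

\end{document}
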